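\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Boh}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ge@nus}{}
\newcommand{\gn}{\mathfrak{g}}
\newcommand{\ca}{\mathfrak{a}}
\newcommand{\cb}{\mathfrak{b}}
\newcommand{\bu}{\mathbf{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rhp}[theorem]{RH problem}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic expansions of R\'enyi entropies of disjoint intervals\\ for critical spin chains}
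\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Calabrese, Cardy and Tonni on the R\'enyi entropies of disjoint blocks of spins for the XX chain and the critical Ising chain. The result covers any number of blocks and every integer index $r\ge2$, and expresses the limit through the theta constants of a cyclic cover of the sphere. For the XX chain with blocks of size of order $N$, the limit is the first term of a full expansion in powers of $N^{-1/r}$ with oscillating coefficients, in which no term of order $N^{-1/r}$ occurs. The proof expands the Christoffel--Darboux kernel of a single block at the Fermi points. The correction kernels have finite rank, and the expansion passes to the Fredholm determinants that couple the blocks.
\end{abstract}

\tableofcontents

\section{Introduction}

In a critical quantum spin chain, the entanglement of one long block of spins measures the central charge of the scaling limit. The entanglement of several blocks is expected to contain much more, namely partition functions on Riemann surfaces of arbitrary genus. We study this prediction for the two standard models. With sites labelled by $\Z'=\Z+\frac12$ and Pauli matrices $\sigma^1_x,\sigma^2_x,\sigma^3_x$ at the site $x$, they are the XX chain
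\begin{equation}\label{eq:XX}
H_{\rm XX}=-\frac12\sum_x\bigl(\sigma^1_x\sigma^1_{x+1}+\sigma^2_x\sigma^2_{x+1}\bigr)-\cos k\sum_x\sigma^3_x,\qquad 0<k<\pi,
\end{equation}
and the critical Ising chain
\begin{equation}\label{eq:Is}
H_{\rm Is}=-\sum_x\bigl(\sigma^1_x\sigma^1_{x+1}+\sigma^3_x\bigr).
\end{equation}
For a bounded set $B\subset\R$, let $\rho_B$ be the reduced density matrix of the ground state on the spins in $B\cap\Z'$. Its R\'enyi entropy of index $r$ is $(1-r)^{-1}\log\tr\rho_B^r$.

The ground states are described by free fermions \cite{LSM}. On a finite interval of sites, introduce the Jordan--Wigner fermions $c_x$, with $c_x^*c_x=(1-\sigma^3_x)/2$. The ground state of \eqref{eq:XX} restricts to the gauge-invariant quasi-free state with
\begin{equation}\label{eq:K}
\langle c_x^*c_y\rangle=K(x,y)=\frac{\sin k(x-y)}{\pi(x-y)}.
\end{equation}
In terms of the Majorana operators $\gamma_{2x-1/2}=c_x+c_x^*$ and $\gamma_{2x+1/2}=\ii(c_x^*-c_x)$, the Hamiltonian \eqref{eq:Is} becomes $\ii\sum_y\gamma_y\gamma_{y+1}$. Its ground state restricts to the quasi-free state in which $\frac12\langle\gamma_y\gamma_{y'}\rangle$ is the kernel \eqref{eq:K} with $k=\pi/2$, conjugated by a plane wave. For one interval, $\tr\rho_B^r$ therefore reduces to Toeplitz determinants. This is the basis of the work of Jin and Korepin \cite{JK} and of Its, Mezzadri and Mo \cite{IMM}. Basor, Ehrhardt and Virtanen \cite{BEV} treated the block Toeplitz determinants with jumps that arise at criticality.

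For several intervals the Toeplitz structure is lost. Moreover, the Jordan--Wigner strings cross the gaps, so the spins and the fermions have different reduced density matrices \cite{IP}. Furukawa, Pasquier and Shiraishi \cite{FPS} proposed a formula for two intervals and $r=2$. Calabrese, Cardy and Tonni used conformal field theory to predict the answer for all integers $r$, for the compactified boson, which covers the XX chain \cite{CCT1}, and for the Ising model \cite{CCT2}. Coser, Tagliacozzo and Tonni \cite{CTT} extended the prediction to any number of intervals. On the lattice, Fagotti and Calabrese \cite{FC} wrote $\tr\rho_B^r$ as a finite sum of Gaussian traces and tested the formulas numerically; see also \cite{ATC}. Coser, Tonni and Calabrese \cite{CTC} matched the summands numerically with spin structures. The observed convergence is slow, with exponents that depend on $r$, as anticipated by Cardy and Calabrese \cite{CC}.

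Rigorous work on disjoint intervals has concerned the simpler fermionic subsystem. The continuum formula of Casini, Fosco and Huerta \cite{CFH} was proved for the von Neumann mutual information by Longo and Xu \cite{LX}, and a lattice version was conjectured in \cite{AEF}. Brightmore et al.\ \cite{BGI} used Riemann--Hilbert (RH) methods for two blocks separated by a single site. No theta functions occur in these results. In classical statistical mechanics, related limits of twisted determinants are known for dimers on surfaces \cite{Basok,Dub}.

We are not aware of a previous proof of the Calabrese--Cardy--Tonni formulas for a spin chain. We prove them for both \eqref{eq:XX} and \eqref{eq:Is}, and for the XX chain we determine the form of the corrections to all orders.

\section{Statement of main results}

Fix integers $m,r\ge2$. For $\bu=(u_1,v_1,\dots,u_m,v_m)$ with $u_1<v_1<\dots<u_m<v_m$, put
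\[
A_j=(u_j,v_j),\qquad B_j=(v_j,u_{j+1}),\qquad A=A_1\cup\dots\cup A_m .
\]
We call $A_1,\dots,A_m,B_1,\dots,B_{m-1}$ the \emph{segments}.

\begin{assumption}\label{ass}
As $N\to\infty$, the vector $\bu$ stays in a compact set of strictly increasing $2m$-tuples, and $N\bu\in\Z^{2m}$.
\end{assumption}

We study the ratio
\begin{equation}\label{eq:M}
\mathcal M_N=\frac{\tr\rho_{NA}^r}{\prod_{j=1}^m\tr\rho_{NA_j}^r}.
\end{equation}
For $m=2$, the quantity $(r-1)^{-1}\log\mathcal M_N$ is the R\'enyi mutual information.

Take copies $U_\alpha$ of the upper and $D_\alpha$ of the lower half-plane, with $\alpha$ modulo $r$. Glue $U_\alpha$ to $D_{\alpha-1}$ along $A$, and to $D_\alpha$ along the rest of the real line. Compactification gives the Riemann surface
\[
\mathcal R:\quad y^r=\prod_{j=1}^m\frac{z-u_j}{z-v_j},\qquad\text{of genus }\gn=(m-1)(r-1).
\]
For a segment $S$, let $S^{(\alpha)}$ be its copy in the boundary of $U_\alpha$, oriented from left to right. By Lemma \ref{lem:bundle} below, the cycles
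\begin{equation}\label{eq:cycles}
\ca_{j,\alpha}=A_j^{(\alpha)}-A_j^{(r)},\qquad
\cb_{j,\alpha}=\sum_{i<j}\bigl(B_i^{(\alpha-1)}-B_i^{(\alpha)}\bigr),\qquad 2\le j\le m,\quad 1\le\alpha\le r-1,
\end{equation}
form a canonical homology basis. Let $\tau$ be its period matrix. For $p,q\in\R^{\gn}$ set
\[
\Theta[p,q](\mathbf z)=\sum_{\mathbf n\in\Z^{\gn}+p}e^{\pi\ii\,\mathbf n\cdot\tau\mathbf n+2\pi\ii\,\mathbf n\cdot(\mathbf z+q)},\qquad
\vartheta_{p,q}=\left|\frac{\Theta[p,q](0)}{\Theta[0,0](0)}\right| .
\]
The denominator is nonzero, as the proof will show. Finally, put
\[
\kappa=\frac16\Bigl(r-\frac1r\Bigr),\qquad
\Xi=\prod_{i<j}\frac{(u_j-u_i)(v_j-v_i)}{(u_j-v_i)(v_j-u_i)},\qquad
\nu_l=\frac{2l-r-1}{2r}\quad(1\le l\le r).
\]
Note that $\sum_l\nu_l=0$ and $2\sum_l\nu_l^2=\kappa$.

\subsection{Expansion of the R\'enyi entropies for the XX chain}

\begin{theorem}\label{thm:XX}
Consider the XX chain with fixed $k\in(0,\pi)$, under Assumption \ref{ass}. For every integer $S\ge1$,
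\begin{equation}\label{eq:main}
\mathcal M_N=\Xi^{\kappa}\,\mathcal F_{\rm XX}+\sum_{s=2}^{S}C_s\,N^{-s/r}+\Boh\bigl(N^{-(S+1)/r}\bigr),
\qquad
\mathcal F_{\rm XX}=\frac1{2^{\gn}}\sum_{p,q\in\{0,\frac12\}^{\gn}}\vartheta_{p,q}^{\,2},
\end{equation}
uniformly in $\bu$. Each $C_s$ is a finite sum
\begin{equation}\label{eq:Cs}
C_s=\sum_{\mathbf h\in\Z^{2m}}c_{s,\mathbf h}(\bu)\,e^{2\ii kN\,\mathbf h\cdot\bu},
\end{equation}
where the functions $c_{s,\mathbf h}$ are continuous and do not depend on $N$.
\end{theorem}

Together with the known behaviour of one block, this determines the entropy itself up to $o(1)$.

\begin{corollary}\label{cor:XX}
In the setting of Theorem \ref{thm:XX},
\[
\tr\rho_{NA}^r=\mathfrak c_r^{\,m}\,(2N\sin k)^{-m\kappa}
\left|\frac{\prod_{i<j}(u_j-u_i)(v_j-v_i)}{\prod_{i,j}(v_j-u_i)}\right|^{\kappa}\mathcal F_{\rm XX}\,\bigl(1+o(1)\bigr),
\]
where $\mathfrak c_r=\prod_{l=1}^r\mathrm G(1+\nu_l)^2\,\mathrm G(1-\nu_l)^2$ and $\mathrm G$ is the Barnes function.
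\end{corollary}

Let us compare with \cite{CCT1}. For $m=2$ write $\Xi=(1-x)^{-1}$, so that $x$ is the cross-ratio of the endpoints, and put $F_a={}_2F_1(a,1-a;1;\cdot)$. Integrating the holomorphic differentials $y^l\ud z/((z-u_1)(z-u_2))$, $1\le l\le r-1$, over the cycles \eqref{eq:cycles} gives
\[
\tau_{\alpha\beta}=\frac{2\ii}{r}\sum_{l=1}^{r-1}\sin\frac{\pi l}{r}\,\cos\frac{2\pi l(\alpha-\beta)}{r}\;\frac{F_{l/r}(1-x)}{F_{l/r}(x)} .
\]
This matrix is purely imaginary. Summing over $q$ and then over $p$ in \eqref{eq:main}, we find
\[
\mathcal F_{\rm XX}=\frac{\Theta(0|2\tau)\,\Theta(0|\tau/2)}{\Theta(0|\tau)^2},
\]
where $\Theta(0|\cdot)$ is the theta constant with zero characteristics. This is the formula of \cite{CCT1} at the XX point. For $r=2$ it equals $\frac12(1+\sqrt x+\sqrt{1-x})$.

\subsection{Limit of the R\'enyi entropies for the critical Ising chain}

\begin{theorem}\label{thm:Is}
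Consider the critical Ising chain under Assumption \ref{ass}. Uniformly in $\bu$,
\[
\mathcal M_N=\Xi^{\kappa/2}\,\mathcal F_{\rm Is}+o(1),\qquad
\mathcal F_{\rm Is}=\frac1{2^{\gn}}\sum_{p,q\in\{0,\frac12\}^{\gn}}\vartheta_{p,q}.
\]
For fixed $\bu$ the error is $\Boh(N^{-1/r})$. Moreover, $\tr\rho^r_{NA_j}=\mathfrak c_r^{1/2}(4N(v_j-u_j))^{-\kappa/2}(1+o(1))$.
\end{theorem}

This is the formula of \cite{CCT2,CTT}. For $m=r=2$ it reads $\mathcal F_{\rm Is}=\frac12(1+x^{1/4}+(1-x)^{1/4})$. In both theorems we obtain the limit of each term of the sum over $p,q$ separately, which also confirms the correspondence proposed in \cite{CTC}. We do not evaluate the coefficients $C_s$ in closed form. Non-integer indices, and hence the von Neumann entropy, are not treated.

\paragraph{On the proofs and the layout of the paper}
The guiding idea is taken from the work of Liu, Mao and Zhang \cite{LMZ} on extreme eigenvalues, which builds on \cite{Bor,YZ}. Near a distinguished point, a Christoffel--Darboux kernel differs from its model only through analytic factors of determinant one. The resulting change in the numerator is divisible by the denominator. Every correction kernel therefore has finite rank, and Fredholm determinants can be expanded by finite-dimensional algebra.

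A union of intervals has no scalar Christoffel--Darboux kernel. We get around this by giving each interval its own copies of the chain. The twisted determinants that make up $\tr\rho^r_{NA}$ then differ from a product of Toeplitz determinants by smooth matrix factors, and these only see the Christoffel--Darboux kernels near the Fermi points $\pm k$. Section \ref{sec:prel} carries out this reduction, in the spirit of the localization arguments of \cite{Basor,BEV,Ehr}. Section \ref{sec:RH} expands the kernel. Section \ref{sec:proof} expands the determinants and evaluates their leading terms, using the link between quasi-permutation jumps and Szeg\H o kernels found by Korotkin \cite{Kor}; see \cite{EG} for cyclic curves.

\paragraph{Notation}
For a projection $P$ we write $P'=I-P$. The Hardy projection $\Pi$ on $L^2(\R)$ is multiplication of the Fourier transform $\mathcal F\psi(\xi)=(2\pi)^{-1/2}\int\psi(x)e^{-\ii x\xi}\ud x$ by $\chi_{\xi>0}$. We put $W(g)=\Pi g\Pi$, acting on the range of $\Pi$. The compression of $\Pi$ to $L^2(B)$ is $\Pi_B$. The operator $K$ with kernel \eqref{eq:K} is the projection of $\ell^2(\Z')$ onto the frequencies $(-k,k)$. Both $\Pi$ and $K$ act componentwise on vectors. A matrix function $g$ on $\R$ acts on $L^2(\R)$ by multiplication by $g(x)$, and on $\ell^2(\Z')$ by multiplication by $g(x/N)$. Finally, $\|\cdot\|_1$ is the trace norm, $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and $\sigma_3=\diag(1,-1)$.

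\section{Preliminaries}\label{sec:prel}

\subsection{From spins to determinants}

Let $g$ be an $r\times r$ matrix function equal to $I$ outside a bounded set. Write $\Gamma(g)$ for its second quantization, acting on the fermions of $r$ independent copies of the chain. For the XX chain, the standard formula for quasi-free states gives
\begin{equation}\label{eq:Z}
\langle\Gamma(g)\rangle=Z_N[g]:=\det\bigl(I+(g-I)K\bigr)=\det(K'+gK).
\end{equation}
Define $\Omega\in SO(r)$ by $\Omega e_\alpha=e_{\alpha-1}$ for $\alpha\ge2$ and $\Omega e_1=(-1)^{r-1}e_r$. Its eigenvalues are $e^{2\pi\ii\nu_l}$. Let $g_0$ equal $\Omega$ on $A$ and $I$ elsewhere.

For $p,q\in\R^{\gn}$ define a step function $w=\diag(w_1,\dots,w_r)$ as follows. On a segment $S$, the entry $w_\alpha$ is the coefficient of $S^{(\alpha)}$ in $q\cdot\ca+p\cdot\cb$. Outside the segments, $w=0$. Then $w$ is traceless at every point. Put
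\[
g_{p,q}=g_0\,e^{2\pi\ii w}.
\]
The next identity is a version of the formulas in \cite{CTC,FC}. We prove it because the signs matter.

\begin{proposition}\label{prop:spin}
For both chains,
\begin{equation}\label{eq:spin}
\tr\rho_{NA}^r=\frac1{2^{\gn}}\sum_{p,q\in\{0,\frac12\}^{\gn}}(-1)^{4p\cdot q}\,\langle\Gamma(g_{p,q})\rangle .
\end{equation}
For a single interval the right-hand side is to be read as $\langle\Gamma(g_0)\rangle$.
\end{proposition}

\begin{proof}
Let $\rho$ be the density matrix of the sites in $(Nu_1,Nv_m)$. A basis vector for $r$ copies is a tuple $X=(X_1,\dots,X_r)$ of sets of occupied sites. We order the fermions first by copy and then by position. Since $\rho$ commutes with the parity of the particle number, $\rho^{\otimes r}$ is the quasi-free state of $r$ independent copies. We have
\[
\tr\rho_{NA}^r=\sum_X\langle X|\rho^{\otimes r}|\widetilde X\rangle,\qquad
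\widetilde X_\alpha=(X_\alpha\setminus NA)\cup(X_{\alpha+1}\cap NA).
\]
The summand vanishes unless all the numbers $a_\alpha=|X_\alpha\cap NA|$ have the same parity. Assume that they do.

We compute the sign in $\Gamma(g_0)|X\rangle=\pm|\widetilde X\rangle$. The particles of $X_1\cap NA$ move past all other particles in $NA$. This gives $(-1)^{(r-1)a_1}$, which cancels against the sign in $\Omega e_1$. Put $b_\alpha=|X_\alpha\setminus NA|$ and $h_{j,\alpha}=\sum_{i<j}|X_\alpha\cap NB_i|$. For $\alpha\ge2$, a particle of $X_\alpha\cap NA_j$ moves past
\[
h_{j,\alpha}+b_{\alpha-1}-h_{j,\alpha-1}
\]
particles outside $NA$. For $\alpha=1$ the count is $\sum_\beta b_\beta$ minus this expression. Summed over all particles, the terms containing $b$ give $\sum_\alpha a_\alpha b_{\alpha-1}+a_1\sum_\beta b_\beta$ modulo $2$, which is even.

For a cycle $c$, let $X(c)$ be obtained by replacing each $S^{(\alpha)}$ in $c$ by $|X_\alpha\cap NS|$. Since $h_{1,\alpha}=0$ and $\sum_\alpha(h_{j,\alpha}-h_{j,\alpha-1})=0$, the remaining exponent is
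\[
\sum_{j,\alpha}|X_\alpha\cap NA_j|\,(h_{j,\alpha}-h_{j,\alpha-1})=-X(\ca)\cdot X(\cb).
\]
Hence
\[
\Gamma(g_{p,q})|X\rangle=(-1)^{X(\ca)\cdot X(\cb)}\,e^{2\pi\ii(q\cdot X(\ca)+p\cdot X(\cb))}|\widetilde X\rangle .
\]
Multiply by $2^{-\gn}(-1)^{4p\cdot q}$ and sum. The sum over $q$ forces $2p\equiv X(\ca)$ modulo $2$, and the result is $|\widetilde X\rangle$.
\end{proof}

\subsection{Comparison with single intervals}\label{sec:compare}

Let $g^{(j)}$ equal $\Omega$ on $A_j$ and $I$ elsewhere, and put
\[
g_*=g^{(1)}\oplus\dots\oplus g^{(m)}\oplus I_2,\qquad M=mr+2 .
\]
The last block is needed only for the Ising chain. By Proposition \ref{prop:spin}, $\langle\Gamma(g_*)\rangle$ is the denominator in \eqref{eq:M}.

Let $P$ be one of $K$, $\Pi$, $\Pi'$. In a constant orthonormal basis, $g_*$ is diagonal with entries $1$ and $\exp(2\pi\ii\nu_l\chi_{A_j})$. After multiplication by $e^{-\pi\ii\nu_l}$, such an entry has real part $\cos\pi\nu_l>0$. So $Pg_*P$ is invertible on the range of $P$, and $P'+g_*P$ is invertible, with bounds independent of $N$. Set
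\[
\mathbf C_P=(P'+g_*P)^{-1}(g_*-I).
\]
The nonzero diagonal entries of $\mathbf C_P$ are the operators
\begin{equation}\label{eq:Centry}
\lambda\,\chi_{A_j}\bigl(I+\lambda\chi_{A_j}P\chi_{A_j}\bigr)^{-1}\chi_{A_j},\qquad \lambda=e^{2\pi\ii\nu_l}-1 .
\end{equation}

A \emph{smooth factor} is a product $a=e^{V_1}\cdots e^{V_d}$, where the $V_i$ are given smooth, compactly supported, traceless $M\times M$ matrix functions. Put
\[
\widehat V=PVP+P'VP',\qquad \widehat a=e^{\widehat V_1}\cdots e^{\widehat V_d}.
\]
For a Schwartz function $V$, the operator $\widehat V-V$ is trace class with trace zero. If $P=\Pi$ or $\Pi'$, it consists of two Hankel operators with Schwartz kernels, and its trace norm is bounded by a Schwartz seminorm of $V$. If $P=K$, its trace norm is at most $N$ times such a seminorm.

For two smooth factors $a,b$ define
\[
X_P=a^{-1}\widehat a-I,\qquad Y_P=b\,\widehat b^{-1}-I,\qquad
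G=\widehat a^{-1}ag_*b\,\widehat b^{-1}=(I+X_P)^{-1}g_*(I+Y_P).
\]
The operators $X_P,Y_P$ are trace class. Since $\det(e^{-V}e^{\widehat V})=e^{\tr(\widehat V-V)}=1$, we have $\det(I+X_P)=\det(I+Y_P)=1$. Put
\begin{equation}\label{eq:Delta}
\Delta_P=\det\bigl[(P'+g_*P)^{-1}(P'+GP)\bigr]=\det\bigl[(Pg_*P)^{-1}PGP\bigr].
\end{equation}
The last determinant is taken on the range of $P$. The two agree by block triangularity.

\begin{lemma}\label{lem:det}
We have $\Delta_K=Z_N[ag_*b]/Z_N[g_*]$, and
\begin{equation}\label{eq:DeltaC}
\Delta_P=\det\bigl(I+X_PP'+Y_PP+\mathbf C_P(P'Y_PP-PX_PP')\bigr).
\end{equation}
If all the exponents in $a$ and $b$ are skew-Hermitian, then $\Delta_{\Pi'}=\overline{\Delta_\Pi}$.
\end{lemma}

\begin{proof}
The operators $\widehat a,\widehat b$ commute with $K$. On its range they have determinant one, because $\tr KV=\frac k\pi\sum_x\tr V(x/N)=0$. This gives the first claim. For \eqref{eq:DeltaC}, use $\det(I+X_P)=1$ and the identities
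\[
(I+X_P)(P'+GP)=(P'+g_*P)+X_PP'+g_*Y_PP,
\]
\[
(P'+g_*P)^{-1}=I-\mathbf C_PP,\qquad (P'+g_*P)^{-1}g_*=I+\mathbf C_PP' .
\]
The operator $G$ is the same for $\Pi$ and $\Pi'$, and it is unitary in the skew-Hermitian case. Then $\Pi+G\Pi'=G(\Pi'+G^*\Pi)$, and likewise for $g_*$. Since $\det(g_*^{-1}G)=1$, it follows that $\Delta_{\Pi'}=\det[(W(g_*)^*)^{-1}W(G)^*]=\overline{\Delta_\Pi}$.
\end{proof}

Next we show that $X_K$ and $Y_K$ are concentrated at the Fermi points. Let $\mathfrak H$ be the sum of two copies of $L^2(\R;\C^M)$, indexed by $\ep=-,+$, and let $\mathbf P=\Pi\oplus\Pi'$. Define $\iota:\mathfrak H\to\ell^2(\Z';\C^M)$ by
\begin{equation}\label{eq:iota}
(\iota\psi)(x)=\sum_{\ep=\pm}\frac{e^{\ii\ep kx}}{\sqrt{2\pi N}}\int_{|\xi|\le\sqrt N}\mathcal F\psi_\ep(\xi)\,e^{\ii\xi x/N}\ud\xi .
\end{equation}
For large $N$ this is a partial isometry, and $K\iota=\iota\mathbf P$. We write $X_{\mathbf P}=X_\Pi\oplus X_{\Pi'}$, and similarly for $Y$ and $\mathbf C$.

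\begin{lemma}\label{lem:loc}
For every $d$, the operator $\langle\xi\rangle^dX_{\mathbf P}\langle\xi\rangle^d$ is trace class, and $\|X_K-\iota X_{\mathbf P}\iota^*\|_1=\Boh(N^{-d})$. The same holds for $Y$. The bounds are uniform when the $V_i$ range over bounded sets of Schwartz functions.
\end{lemma}

\begin{proof}
Expand the exponentials in $X_P=a^{-1}(\widehat a-a)$ and telescope. This writes $X_P$ as a series of products of the $V_i$ and $\widehat V_i$, each containing one factor $\widehat V_i-V_i$. The coefficients of the products of length $n$ have total size at most $C^n/n!$.

Given $\Lambda\ge1$, discard the products of length greater than $\Lambda$. In the others, cut off the Fourier transform of each $V_i$ smoothly to $|\xi|\le\Lambda$. Call the result $X_P^\Lambda$. For every $d$, the error in trace norm is $\Boh(\Lambda^{-d})$ if $P=\mathbf P$, and $\Boh(N\Lambda^{-d})$ if $P=K$.

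Measure lattice frequencies in units of $1/N$. After the cutoff, $\widehat V_i-V_i$ involves only frequencies within distance $\Lambda$ of a jump of $P$. Every other factor moves frequencies by at most $\Lambda$. So $X_P^\Lambda$ involves only frequencies within distance $\Lambda^2$ of the jumps. Summing over dyadic $\Lambda$ proves the first claim. For the second take $\Lambda=N^{1/5}$. All frequencies then stay inside the windows in \eqref{eq:iota}, where $\iota$ intertwines the lattice and continuum operators exactly. Thus $X_K^\Lambda=\iota X_{\mathbf P}^\Lambda\iota^*$. The proof for $Y$ is the same.
\end{proof}

\subsection{Finite-rank perturbations of a determinant}

We use the standard bound \cite[Theorem 3.4]{Sim}
\begin{equation}\label{eq:lip}
|\det(I+\mathbf B)-\det(I+\mathbf B')|\le\|\mathbf B-\mathbf B'\|_1\,e^{1+\|\mathbf B\|_1+\|\mathbf B'\|_1}.
\end{equation}
We also need the minor expansion of \cite[Proposition 3.1]{LMZ} without its invertibility hypothesis, because the leading determinant vanishes for every odd spin structure.

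\begin{lemma}\label{lem:rank}
Let $\mathbf B$ be trace class and let $\mathbf F_1,\dots,\mathbf F_n$ have rank at most one. Then $\det(I+\mathbf B+\sum_\mu c_\mu\mathbf F_\mu)$ is a polynomial of degree at most one in each $c_\mu$. Its coefficients are continuous in $\mathbf B$ and the $\mathbf F_\mu$ with respect to the trace norm.
\end{lemma}

\begin{proof}
Write $\mathbf F_\mu=\phi_\mu\langle\psi_\mu,\cdot\rangle$. If $I+\mathbf B$ is invertible, the determinant equals
\[
\det(I+\mathbf B)\,\det\bigl(\delta_{\mu\nu}+c_\nu\langle\psi_\mu,(I+\mathbf B)^{-1}\phi_\nu\rangle\bigr)_{\mu,\nu=1}^n .
\]
In general, replace $\mathbf B$ by $t\mathbf B$, let $t\to1$ and use \eqref{eq:lip}. The coefficients are linear combinations of the values at $c\in\{0,1\}^n$, so they are continuous.
\end{proof}

\subsection{The Szeg\H o kernel}

Given a canonical basis, let $\mathcal S_{0,0}$ be the spin bundle on $\mathcal R$ with zero characteristics. Equivalently, its quadratic form on $H_1(\mathcal R;\Z_2)$ vanishes on all basis cycles \cite{Mum}. Let $\mathcal S_{p,q}$ be its twist by the multipliers $e^{2\pi\ii p_i}$ along $\ca_i$ and $e^{-2\pi\ii q_i}$ along $\cb_i$.

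We use two classical facts \cite[Chapters I--II]{Fay}. First, $\mathcal S_{p,q}$ has a nonzero holomorphic section if and only if $\Theta[p,q](0)=0$. Second, if $\Theta[p,q](0)\ne0$, there is a Szeg\H o kernel. It is a section of $\mathcal S_{p,q}$ in the first variable and of $\mathcal S_{-p,-q}$ in the second, and is holomorphic off the diagonal. Near the diagonal, in any local coordinate, it has the form
\begin{equation}\label{eq:szego}
\Bigl(\frac1{z-\zeta}+\frac{\eta}{\mathrm dz}+\Boh(z-\zeta)\Bigr)\sqrt{\mathrm dz}\sqrt{\mathrm d\zeta},\qquad
\eta=\sum_i\partial_i\log\Theta[p,q](0)\,\varpi_i ,
\end{equation}
where the $\varpi_i$ are the normalized holomorphic differentials.

\begin{lemma}\label{lem:bundle}
The cycles \eqref{eq:cycles} form a canonical basis. Sections of $\mathcal S_{-p,-q}$ can be written as $f_{+,\alpha}\sqrt{\mathrm dz}$ on $U_\alpha$ and $f_{-,\alpha}\sqrt{\mathrm dz}$ on $D_\alpha$, where
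\begin{equation}\label{eq:glue}
f_-=g_{p,q}\,f_+\quad\text{on }\R .
\end{equation}
Holomorphy at an endpoint $x$ means $f_\pm=\Boh(|z-x|^{(1-r)/(2r)})$, and holomorphy at infinity means $f_\pm=\Boh(1/z)$. Both bounds are of Hardy class $H^2$.
\end{lemma}

\begin{proof}
The cycle $B_i^{(\alpha-1)}-B_i^{(\alpha)}$ is homologous to a lift of a counterclockwise Jordan curve around $B_i$. This lift lies in $D_{\alpha-1}\cup U_\alpha$, and crosses $A_{i+1}^{(\alpha)}$ upwards and $A_i^{(\alpha)}$ downwards. These lifts can be chosen disjoint. Similarly, the cycles $A_j^{(\alpha+1)}-A_j^{(\alpha)}$ are homologous to disjoint lifts, lying in $U_\alpha\cup D_\alpha$, of Jordan curves around the $A_j$. So the $\ca$-cycles have zero intersection numbers with one another, and so do the $\cb$-cycles. The crossings just listed telescope to $\ca_{i,\beta}\circ\cb_{j,\alpha}=\delta_{ij}\delta_{\alpha\beta}$.

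Let $p=q=0$. The transition factors in \eqref{eq:glue} are then signs, and their product around a branch point is $(-1)^{r-1}$. In the local coordinate $t=(z-x)^{1/r}$ this cancels the monodromy of $\sqrt{\mathrm dz}=\sqrt r\,t^{(r-1)/2}\sqrt{\mathrm dt}$. Hence \eqref{eq:glue} defines a spin bundle, with the stated local conditions.

Along each of the lifted Jordan curves the product of the transition signs is $+1$. So the spin structure on the curve is the one induced from a disc in the $z$-plane. By Johnson's description \cite{Joh}, the quadratic form vanishes on such a curve. It is additive on cycles with zero intersection number, so it vanishes on \eqref{eq:cycles}. The bundle is therefore $\mathcal S_{0,0}$.

For general $p,q$, crossing $S^{(\alpha)}$ downwards contributes the additional multiplier $e^{-2\pi\ii w_\alpha}$. Along a cycle $c$ these multiply to $\exp(-2\pi\ii\,c\circ(q\cdot\ca+p\cdot\cb))$. This equals $e^{-2\pi\ii p_i}$ for $c=\ca_i$ and $e^{2\pi\ii q_i}$ for $c=\cb_i$.
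\end{proof}

\section{Asymptotic analysis of the RH problem for one interval}\label{sec:RH}

Fix one of the intervals, call it $(u,v)$, and put $n=N(v-u)$. Let $\nu$ be a nonzero $\nu_l$ and $\lambda=e^{2\pi\ii\nu}-1$. Then
\begin{equation}\label{eq:nu}
2\nu\in\tfrac1r\Z,\qquad |2\nu|\le1-\tfrac1r .
\end{equation}
For $P=K$, the operator \eqref{eq:Centry} is $\lambda T_n^{-1}$. Here $T_n$ is the symmetric Toeplitz matrix whose symbol $f(e^{\ii\theta})$ equals $e^{2\pi\ii\nu}$ for $|\theta|<k$ and $1$ for $k<|\theta|\le\pi$. The polynomials orthogonal with respect to $f$ form the first column of the solution of the following problem.

\begin{rhp}\hfill
\begin{itemize}
\item[\rm(a)] $Y$ is a $2\times2$ matrix function, analytic off the unit circle, with at most logarithmic singularities at $z_\pm=e^{\pm\ii k}$.
\item[\rm(b)] On the positively oriented circle, $Y_+=Y_-\begin{pmatrix}1&z^{-n}f(z)\\0&1\end{pmatrix}$.
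\item[\rm(c)] $Y(z)z^{-n\sigma_3}\to I$ as $z\to\infty$.
\end{itemize}
\end{rhp}

The Christoffel--Darboux formula, see \cite[Section 2]{DIK}, can be written as
\begin{equation}\label{eq:CD}
\sum_{x,y=0}^{n-1}z^{-x}\,(T_n^{-1})_{xy}\,(z')^{y}=\frac{z^{1-n}}{z'-z}\,\det\bigl[Y(z)e_1,\,Y(z')e_1\bigr].
\end{equation}

\subsection{Steepest descent}

The symbol $f$ has two pure jumps, with Fisher--Hartwig exponents $\pm\nu$ that differ by less than one. Deift, Its and Krasovsky \cite[Section 4]{DIK} carried out the steepest descent analysis in this range. One normalizes $Y$ at infinity and opens lenses along the two arcs. The global parametrix is built from the Szeg\H o function $((z-z_+)/(z-z_-))^\nu$, and the local parametrices in small discs $\mathcal U_\pm$ around $z_\pm$ are built from confluent hypergeometric functions. Since $f$ is piecewise constant, their result takes the following form.

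\begin{proposition}[{\cite[Section 4]{DIK}}]\label{prop:DIK}
Put $\omega^{1/2}=e^{\ii kn/2}n^{-\nu}$. For large $n$ and $z=e^{\ii\theta}\in\mathcal U_\ep$,
\begin{equation}\label{eq:local}
Y(z)e_1=e^{\ii n\theta/2}\,R(z)E_\ep(z)\,\phi_\ep(\zeta),\qquad
\zeta=n(\theta-\ep k),\qquad E_\ep(z)=\bigl(\omega^{\ep/2}d_\ep(z)\bigr)^{\sigma_3}.
\end{equation}
Here $d_\ep$ is analytic and zero-free near $\overline{\mathcal U_\ep}$. The vector $\phi_\ep=(\phi_{\ep,1},\phi_{\ep,2})^T$ is entire, with at most polynomial growth on $\R$. Neither depends on $n$. The matrix $R$ has determinant one and tends to $I$ at infinity. Its jumps are $I+\Boh(e^{-cn})$ on the lens boundaries outside the discs, and
\begin{equation}\label{eq:jumpR}
E_\ep\Bigl(I+\sum_{l=1}^{L}\Psi_{\ep,l}\,\zeta^{-l}+\Boh(n^{-L-1})\Bigr)E_\ep^{-1}\qquad\text{on }\partial\mathcal U_\ep,
\end{equation}
for every $L$, with constant matrices $\Psi_{\ep,l}$. It is analytic elsewhere.
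\end{proposition}

The $l$th term of \eqref{eq:jumpR} depends on $n$ through $n^{-l}$ on the diagonal and through $\omega^{\pm1}n^{-l}$ off the diagonal. By \eqref{eq:nu},
\begin{equation}\label{eq:size}
|\omega^hn^{-l}|=n^{-s/r}\quad\text{with an integer }s\ge l,\qquad\text{whenever }|h|\le l .
\end{equation}
In particular $R$ solves a small-norm problem. Its Neumann series gives, uniformly on smaller discs,
\begin{equation}\label{eq:R}
R(z)=I+\sum_{l=1}^{L}\sum_{|h|\le l}\omega^hn^{-l}R_{l,h}(z)+\Boh\bigl(n^{-(L+1)/r}\bigr).
\end{equation}
The matrices $R_{l,h}$ are analytic and independent of $n$. They are diagonal for even $h$ and off-diagonal for odd $h$, because this property is preserved under products and Cauchy transforms.

\subsection{Expansion of the kernel at the Fermi points}

In the Fourier variables, the operator $\iota^*\lambda T_n^{-1}\iota$ has the kernel
\[
C_N^{\ep\ep'}(\xi,\xi')=\frac{\lambda}{2\pi N}\sum_{x,y\in\Z'\cap(Nu,Nv)}e^{-\ii x\theta}\,(T_n^{-1})_{xy}\,e^{\ii y\theta'},\qquad
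\theta=\ep k+\frac\xi N,\quad\theta'=\ep'k+\frac{\xi'}N,
\]
for $|\xi|,|\xi'|\le\sqrt N$, and zero elsewhere. Let $C^-$ and $C^+$ be the Fourier kernels of \eqref{eq:Centry} for $P=\Pi$ and $P=\Pi'$, respectively. They are bounded and continuous.

\begin{proposition}\label{prop:kernel}
For every $S$ there is a $d$ such that, for all real $\xi,\xi'$,
\begin{equation}\label{eq:kernel}
C_N^{\ep\ep'}(\xi,\xi')=\delta_{\ep\ep'}C^\ep(\xi,\xi')+\sum_{s=1}^SN^{-s/r}L_s^{\ep\ep'}(\xi,\xi')+\Boh\bigl(N^{-(S+1)/r}\langle\xi\rangle^d\langle\xi'\rangle^d\bigr).
\end{equation}
We have $L_1^{\ep\ep}=0$. Each $L_s^{\ep\ep'}$ is a finite linear combination of the rank-one kernels
\begin{equation}\label{eq:rankone}
e^{2\ii kN(h_1u+h_2v)}\;e^{\ii(u+v)(\xi'-\xi)/2}\;\xi^{\mu}(\xi')^{\mu'}\,\phi_{\ep,i}\bigl((v-u)\xi\bigr)\,\phi_{\ep',i'}\bigl((v-u)\xi'\bigr),
\end{equation}
with integers $h_1,h_2$ and $\mu,\mu'\ge0$. The coefficients are independent of $N$ and continuous in $(u,v)$.
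\end{proposition}

\begin{proof}
It suffices to treat $|\xi|,|\xi'|\le\sqrt N$, since outside this window \eqref{eq:kernel} follows by increasing $d$. Put $H_\ep=RE_\ep$, so that $\det H_\ep=1$. Then \eqref{eq:CD} and \eqref{eq:local} give
\begin{equation}\label{eq:quot}
C_N^{\ep\ep'}=\frac{\lambda\,e^{\ii N(u+v)(\theta'-\theta)/2}}{4\pi\ii N\sin\frac{\theta'-\theta}2}\,
\det\bigl[\phi_\ep(\zeta),\ H_\ep(z)^{-1}H_{\ep'}(z')\,\phi_{\ep'}(\zeta')\bigr],
\end{equation}
where $\zeta=(v-u)\xi$ and $\zeta'=(v-u)\xi'$. Because $\det R=1$, the matrix $R^{-1}$ also has an expansion of the form \eqref{eq:R}.

\emph{The case $\ep=\ep'$.} Write
\begin{equation}\label{eq:divide}
H_\ep(z)^{-1}H_\ep(z')=I+(\theta'-\theta)\,Q_n(\theta,\theta'),\qquad
Q_n=H_\ep(z)^{-1}\frac{H_\ep(z')-H_\ep(z)}{\theta'-\theta}.
\end{equation}
By \eqref{eq:R} and Cauchy's formula, $Q_n$ has a uniform expansion with coefficients analytic in $(\theta,\theta')$. Conjugation by $\omega^{\ep\sigma_3/2}$ multiplies the off-diagonal entries by $\omega^{\pm1}$. Hence the monomials $\omega^hn^{-l}$ in $n^{-1}Q_n$ have $h$ even and $l\ge\max(1,|h|)$. By \eqref{eq:size}, and since $r\ge2$, each of them has size $n^{-s/r}$ with an integer $s\ge2$.

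The factor $\theta'-\theta$ in \eqref{eq:divide} cancels the zero of the sine in \eqref{eq:quot}. Taylor expansion of the analytic coefficients in $\xi/N$ and $\xi'/N$ now produces terms \eqref{eq:rankone}, with a remainder as in \eqref{eq:kernel}.

For the identity matrix in \eqref{eq:divide}, use
\[
\frac1{2N\sin\frac{\theta'-\theta}2}=\frac1{\xi'-\xi}+\frac1N\,\varphi\Bigl(\frac{\xi'-\xi}N\Bigr),
\]
where $\varphi$ is analytic at zero. The second summand again gives terms \eqref{eq:rankone} with $s\ge2$. The first gives a kernel that does not depend on $N$.

\emph{The case $\ep\ne\ep'$.} Now the sine stays away from zero. In $E_\ep^{-1}R^{-1}RE_{\ep'}$ it is the diagonal entries that acquire a factor $\omega^{\pm1}$. After including the factor $1/N$, the monomials are $\omega^hn^{-l}$ with $h$ odd and $l\ge|h|$. Their phases combine with $e^{\ii\ep'kN(u+v)}$ to give $e^{\ii kN((\ep'-h)u+(\ep'+h)v)}$, and $\ep'\pm h$ are even. Taylor expansion gives \eqref{eq:kernel} with leading term zero.

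\emph{The leading term.} It remains to identify the limit of $\iota^*\lambda T_n^{-1}\iota$. Let $\chi=\chi_{(u,v)}$, and let $\psi$ have a smooth, compactly supported Fourier transform. For a Schwartz function $V$ we have $V\iota\psi-\iota V\psi\to0$. By Riemann sums, $\limsup\|(\chi-V)\iota\psi\|\le C_\psi\|\chi-V\|_{L^2}$. So $\chi\iota-\iota\chi\to0$ strongly. Since $K\iota=\iota\mathbf P$ and the inverses are uniformly bounded,
\[
(I+\lambda\chi K)^{-1}\lambda\chi\,\iota-\iota\,(I+\lambda\chi\mathbf P)^{-1}\lambda\chi\to0\quad\text{strongly}.
\]
The $N$-independent kernel found above is therefore $\delta_{\ep\ep'}C^\ep$.
\end{proof}

\section{Proofs of main results}\label{sec:proof}

Smooth factors will be constructed for one configuration $\bu$. They are carried to the other configurations by diffeomorphisms of $\R$ that match the endpoints and depend smoothly on $\bu$. All estimates are then uniform under Assumption \ref{ass}.

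\subsection{Expansion of the determinants}

\begin{proposition}\label{prop:expand}
For smooth factors $a,b$ and every $S\ge1$,
\[
\frac{Z_N[ag_*b]}{Z_N[g_*]}=\Delta_\Pi\,\Delta_{\Pi'}+\sum_{s=2}^SC_s[a,b]\,N^{-s/r}+\Boh\bigl(N^{-(S+1)/r}\bigr).
\]
The leading term is continuous in $\bu$, and the $C_s[a,b]$ have the form \eqref{eq:Cs}. All terms and error constants are bounded when the exponents of $a$ and $b$ range over bounded sets of Schwartz functions.
\end{proposition}

\begin{proof}
Put $\mathbf X_0=X_{\mathbf P}\mathbf P'+Y_{\mathbf P}\mathbf P$ and $\mathbf X_1=\mathbf P'Y_{\mathbf P}\mathbf P-\mathbf PX_{\mathbf P}\mathbf P'$. The operator $\mathbf C_K$ is uniformly bounded. By Lemmas \ref{lem:det} and \ref{lem:loc}, the bound \eqref{eq:lip} and cyclicity of the determinant, the ratio equals
\[
\det\bigl(I+\mathbf X_0+(\iota^*\mathbf C_K\iota)\,\mathbf X_1\bigr)
\]
up to an error smaller than any power of $N$. Take $d$ from Proposition \ref{prop:kernel} and put $\mathsf w=\langle\xi\rangle^{d+1}$. By cyclicity again, this determinant is
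\[
\det\bigl(I+\mathsf w^{-1}\mathbf X_0\mathsf w+(\mathsf w^{-1}\iota^*\mathbf C_K\iota\,\mathsf w^{-1})(\mathsf w\mathbf X_1\mathsf w)\bigr).
\]
The operator $\mathsf w\mathbf X_1\mathsf w$ is trace class. Insert \eqref{eq:kernel} for each diagonal entry of $\mathbf C_K$, taking $d$ so large that all the weighted kernels are Hilbert--Schmidt. By \eqref{eq:lip}, the remainder contributes $\Boh(N^{-(S+1)/r})$.

What is left is a determinant as in Lemma \ref{lem:rank}, with $c_\mu$ of the form $N^{-s/r}e^{2\ii kN\mathbf h\cdot\bu}$ and $s\ge1$. The operators $\mathbf B,\mathbf F_\mu$ are independent of $N$ and continuous in $\bu$. The determinant is thus a polynomial in the $c_\mu$. Its constant term is $\Delta_\Pi\Delta_{\Pi'}$, by \eqref{eq:DeltaC}.

Conjugation by $I\oplus(-I)$ on $\mathfrak H$ fixes $\mathbf X_0$ and $\mathbf X_1$ and changes the sign of the blocks with $\ep\ne\ep'$. So the polynomial is even in the $c_\mu$ that belong to those blocks. As $L_1^{\ep\ep}=0$, there is no term of order $N^{-1/r}$.
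\end{proof}

\subsection{Evaluation of the leading term}\label{sec:lead}

We first write $g_{p,q}\oplus I$ in the form $ag_*b$. Choose smooth cutoffs $\chi_j$ with disjoint compact supports, with $\chi_j=1$ near $\overline{A_j}$. With $m\times m$ matrix units $\mathsf E_{ij}$, put
\[
\varrho=\exp\Bigl(\frac\pi2\sum_{j\ge2}\chi_j\,(\mathsf E_{1j}-\mathsf E_{j1})\otimes I_r\Bigr)\oplus I_2 .
\]
On $A_j$ this rotation takes the $j$th block to the first. Hence $\varrho g_*\varrho^{-1}=g_0\oplus I$.

Next we choose diagonal, traceless, purely imaginary $V_\pm\in C_c^\infty$ with
\begin{equation}\label{eq:V}
g_0^{-1}V_-g_0+V_+=2\pi\ii w .
\end{equation}
The map $V\mapsto\Omega^{-1}V\Omega-V$ is a bijection of the traceless diagonal matrices. So $V_-$ can be chosen constant near each endpoint in such a way that $g_0^{-1}V_-g_0$ and $2\pi\ii w$ have the same jump there. Then \eqref{eq:V} defines a smooth $V_+$. Extending $V_\pm$ by a zero block, we obtain
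\begin{equation}\label{eq:ab}
g_{tp,tq}\oplus I=a_t\,g_*\,b_t,\qquad a_t=e^{tV_-}\varrho,\qquad b_t=\varrho^{-1}e^{tV_+}.
\end{equation}
Let $\Delta(t)$ be the determinant $\Delta_\Pi$ for these factors. It is an entire function of $t$.

\begin{proposition}\label{prop:lead}
We have $\Theta[0,0](0)\ne0$ and $|\Delta(1)|=\Xi^{\kappa/2}\,\vartheta_{p,q}$.
\end{proposition}

\begin{proof}
\emph{Step 1: two kernels.} For a bounded $g$ with $W(g)$ invertible, put
\[
\mathbf R_+=W(g)^{-1}\Pi g\Pi',\qquad \mathbf R_-=\Pi'g\,W(g)^{-1}\Pi .
\]
For nonreal $\zeta$ let $k_\zeta(z)=I/(z-\zeta)$. Suppose that $\mathsf S(\cdot,\zeta)$ is a matrix function with $\mathsf S_-=g\,\mathsf S_+$ on $\R$, and that $\mathsf S(\cdot,\zeta)-k_\zeta$ is of class $H^2$ in the half-plane containing $\zeta$, while $\mathsf S(\cdot,\zeta)$ is of class $H^2$ in the other.

If $\operatorname{Im}\zeta>0$, then $\Pi g\mathsf S_+=0$, whence $\mathbf R_+k_\zeta=-(\mathsf S_+-k_\zeta)$. If $\operatorname{Im}\zeta<0$, then $W(g)\mathsf S_+=k_\zeta$, whence $\mathbf R_-k_\zeta=\mathsf S_--k_\zeta$. The $k_\zeta$ are multiples of the reproducing kernels of the Hardy spaces. So $\mathbf R_\pm$ has the analytic kernel
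\begin{equation}\label{eq:Rkernel}
\mathbf R_\pm(z,\zeta)=-\frac1{2\pi\ii}\Bigl(\mathsf S(z,\zeta)-\frac I{z-\zeta}\Bigr),\qquad \pm\operatorname{Im}z>0,\quad\pm\operatorname{Im}\zeta>0 .
\end{equation}

\emph{Step 2: the value at $t=0$.} This is a continuum computation of the kind made in \cite{LX}. Here $G=Ug_*U^{-1}$, where $U=\widehat\varrho^{\,-1}\varrho$ has determinant one and $U^{-1}\Pi U=\varrho^{-1}\Pi\varrho$. Therefore
\[
\Delta(0)=\det\Bigl[\bigl(I+(g_*-I)\Pi\bigr)^{-1}\bigl(I+(g_*-I)\varrho^{-1}\Pi\varrho\bigr)\Bigr].
\]
Restrict to the vectors whose $j$th block is supported in $A_j$, and diagonalize $\Omega$. This gives $\Delta(0)=\prod_l\mathfrak d(\nu_l)$, where
\[
\mathfrak d(\nu)=\det\Bigl[\Bigl(I+\lambda\bigoplus_j\Pi_{A_j}\Bigr)^{-1}(I+\lambda\Pi_A)\Bigr],\qquad\lambda=e^{2\pi\ii\nu}-1,\quad|\nu|<\tfrac12 .
\]
For the scalar function $g=\exp(2\pi\ii\nu\chi_A)$ one has
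\[
e^{2\pi\ii\nu}\,\Pi_A(I+\lambda\Pi_A)^{-1}=\chi_AW(g)^{-1}\Pi g\chi_A=\chi_A(\Pi+\mathbf R_+)\chi_A .
\]
The same holds for each $A_j$, with an operator $\mathbf R_+^{(j)}$. Hence
\[
\frac{\mathrm d}{\mathrm d\nu}\log\mathfrak d(\nu)=2\pi\ii\sum_j\tr\chi_{A_j}\bigl(\mathbf R_+-\mathbf R_+^{(j)}\bigr)\chi_{A_j}.
\]
Step 1 applies with $\mathsf S(z,\zeta)=\mathsf d(z)/(\mathsf d(\zeta)(z-\zeta))$ and $\mathsf d(z)=\prod_i((z-u_i)/(z-v_i))^\nu$. In particular $\mathbf R_+(x,x)=-\mathsf d'(x)/(2\pi\ii\,\mathsf d(x))$. The operators under the trace are trace class, with kernels continuous on $A_j\times A_j$, so we may integrate their diagonals:
\[
\frac{\mathrm d}{\mathrm d\nu}\log\mathfrak d(\nu)=\nu\sum_{i\ne j}\int_{A_j}\Bigl(\frac1{x-v_i}-\frac1{x-u_i}\Bigr)\ud x=2\nu\log\Xi .
\]
Thus $\mathfrak d(\nu)=\Xi^{\nu^2}$ and $\Delta(0)=\Xi^{\kappa/2}$.

\emph{Step 3: the dependence on $t$.} Let $g=g_{tp,tq}$ with $t$ real and small. The operator $W(g_0)$ is invertible for the same reason as $W(g_*)$, so $W(g)$ is invertible. By Lemma \ref{lem:bundle}, a holomorphic section of $\mathcal S_{-tp,-tq}$ gives a vector in $\ker W(g)$. So there is no nonzero section, and $\Theta[-tp,-tq](0)\ne0$. Step 1 therefore applies, with $\mathsf S$ the matrix formed by the values of the Szeg\H o kernel of $\mathcal S_{-tp,-tq}$ on the $r$ sheets.

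The compression $\Pi G\Pi$ is conjugate, by the $t$-independent operator $\widehat\varrho$, to
\[
e^{-tW(V_-)}\,W(g)\,e^{-tW(V_+)}\oplus I .
\]
Since $\partial_tg=V_-g+gV_+$, differentiation of \eqref{eq:Delta} gives
\begin{equation}\label{eq:var}
\frac{\mathrm d}{\mathrm dt}\log\Delta(t)=\tr\bigl(\Pi V_-\Pi'\,\mathbf R_-\bigr)+\tr\bigl(\Pi'V_+\Pi\,\mathbf R_+\bigr).
\end{equation}
Replace $\mathbf R_\pm$ by $e^{-\delta|\xi|}\mathbf R_\pm e^{-\delta|\xi|}$. As $\delta\downarrow0$ the traces converge to those in \eqref{eq:var}, because $\Pi V_-\Pi'$ and $\Pi'V_+\Pi$ are trace class. The regularized operators have the kernels $\mathbf R_\pm(x\pm\ii\delta,y\pm\ii\delta)$. As half-differentials, these are smooth on the product of two compactified lines, so the operators are trace class. The regularized traces are thus the integrals of $\tr V_\pm(x)\mathbf R_\pm(x\pm\ii\delta,x\pm\ii\delta)$ over $\R$.

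Only the diagonal entries of $\mathbf R_\pm$ enter. By \eqref{eq:szego} and \eqref{eq:Rkernel}, they are the values of $-(2\pi\ii)^{-1}\eta/\mathrm dz$ on $U_\alpha$ and on $D_\alpha$. They are $\Boh(|z-x|^{1/r-1})$ at an endpoint $x$, so dominated convergence applies. Each real edge of $\mathcal R$ is counted once from above and once from below. By \eqref{eq:V}, the two weights on $S^{(\alpha)}$ add up to $2\pi\ii w_\alpha$, and those on the unbounded edges add up to zero. Hence
\[
\frac{\mathrm d}{\mathrm dt}\log\Delta(t)=-\int_{q\cdot\ca+p\cdot\cb}\eta=-(q+\tau p)\cdot\nabla\log\Theta[-tp,-tq](0).
\]
Termwise differentiation of the theta series shows that the right-hand side equals
\[
\frac{\mathrm d}{\mathrm dt}\log\Theta[-tp,-tq](0)-2\pi\ii t\,p\cdot q .
\]
Take real parts and use $\Theta[-p,-q](0)=\Theta[p,q](0)$. This gives $|\Delta(t)|^2=\Xi^\kappa\vartheta_{tp,tq}^2$ for small real $t$. Both sides are real analytic on $\R$, so the identity holds at $t=1$.
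\end{proof}

\subsection{Proofs of Theorem \ref{thm:XX} and Corollary \ref{cor:XX}}

Apply Proposition \ref{prop:expand} to \eqref{eq:ab} with $t=1$. The exponents are skew-Hermitian, so Lemma \ref{lem:det} and Proposition \ref{prop:lead} give, for all real $p,q$,
\begin{equation}\label{eq:each}
\frac{Z_N[g_{p,q}]}{Z_N[g_*]}=\Xi^\kappa\,\vartheta_{p,q}^2+\sum_{s=2}^SC_s[a_1,b_1]\,N^{-s/r}+\Boh\bigl(N^{-(S+1)/r}\bigr).
\end{equation}
Insert this into \eqref{eq:spin}. The terms with $(-1)^{4p\cdot q}=-1$ belong to odd characteristics, for which $\vartheta_{p,q}=0$. The leading terms therefore add up to $\Xi^\kappa\mathcal F_{\rm XX}$, which proves Theorem \ref{thm:XX}.

For $|\nu|<\frac12$, the Fisher--Hartwig formula \cite{Basor,DIK} states that
\[
\det T_n=e^{2\ii k\nu n}(2n\sin k)^{-2\nu^2}\,\mathrm G(1+\nu)^2\,\mathrm G(1-\nu)^2\,(1+o(1)).
\]
Multiplying over $\nu=\nu_l$, we obtain
\begin{equation}\label{eq:one}
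\tr\rho^r_{NA_j}=Z_N[g^{(j)}]=\mathfrak c_r\bigl(2N(v_j-u_j)\sin k\bigr)^{-\kappa}(1+o(1)).
\end{equation}
Since $\mathcal F_{\rm XX}\ge2^{-\gn}$, Corollary \ref{cor:XX} follows. \qed

\subsection{Proof of Theorem \ref{thm:Is}}

In this subsection $\langle\cdot\rangle$ refers to independent copies of the Ising chain, $Z_{2N}$ is the determinant in \eqref{eq:Z} with $k=\pi/2$, and $p,q\in\{0,\frac12\}^{\gn}$. Then $g_{p,q}$ takes values in $SO(r)$.

\emph{Step 1: doubling.} We use the relation between the two chains that was exploited in \cite{IJ}. At a Majorana site $y$, the group $Spin(M)$ is realized in the even Clifford algebra of $\gamma_{y,1},\dots,\gamma_{y,M}$. The element $\exp(\frac14\sum V_{\alpha\beta}\gamma_{y,\alpha}\gamma_{y,\beta})$ is a lift of $e^V$. For a function $\widetilde g:\R\to Spin(M)$ equal to $1$ outside a bounded set, let $\Sigma(\widetilde g)$ be the product over $y$ of the commuting elements $\widetilde g(y/2N)$. If $g$ is the projection of $\widetilde g$ to $SO(M)$, the trace formula for Gaussian operators (see \cite{Kli}) reads
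\begin{equation}\label{eq:square}
\langle\Sigma(\widetilde g)\rangle^2=Z_{2N}[g].
\end{equation}
By analyticity it holds on the complexified group as well. For antisymmetric $V$,
\[
\sum_{\alpha,\beta}V_{\alpha\beta}\,c^*_{x,\alpha}c_{x,\beta}=\frac14\sum_{y=2x\pm1/2}\ \sum_{\alpha,\beta}V_{\alpha\beta}\,\gamma_{y,\alpha}\gamma_{y,\beta}.
\]
So $\Gamma(g)=\Sigma(\widetilde g)$ whenever $\widetilde g$ is constant on each segment and equal to $1$ outside the segments. The choice of lift on a segment is irrelevant, because each segment contains an even number of Majorana sites.

Put $F_N=\langle\Gamma(g_{p,q})\rangle/\langle\Gamma(g_*)\rangle$. By \eqref{eq:square} and \eqref{eq:each},
\begin{equation}\label{eq:F2}
F_N^2=\Xi^\kappa\,\vartheta_{p,q}^2+\Boh(N^{-2/r}).
\end{equation}
The statement on one block follows in the same way from \eqref{eq:one}, because $\tr\rho^r_{NA_j}>0$. The rest of the theorem follows from \eqref{eq:spin} and \eqref{eq:F2} once we show that every limit point of $F_N$ is nonnegative. We may assume that $\bu$ converges. The continuum operators below refer to its limit.

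\emph{Step 2: a pairing of singular values.} Let $g$ take values in $SO(M)$. We recall why the eigenvalues of $W(g)^*W(g)$ in $(0,1)$ of finite multiplicity have even multiplicity. The operators $J_1=\ii(2\Pi-I)$ and $J_2=g^{-1}J_1g$ are orthogonal complex structures on $L^2(\R;\R^M)$, and
\[
W(g)^*W(g)=\Pi\bigl(\tfrac12-\tfrac14(J_1J_2+J_2J_1)\bigr).
\]
On an eigenspace of $J_1J_2+J_2J_1$ with eigenvalue in $(-2,2)$, the operators $J_1,J_2$ generate the quaternions. The real dimension of the eigenspace is thus divisible by four, and $\Pi$ selects half of its complexification. As a consequence, the parity of $\dim\ker W(g)$ is constant along norm-continuous families in which $W(g)$ is Fredholm.

\emph{Step 3: real factors.} Let $g=g_{p,q}\oplus I$. At an endpoint $x$, the jump $g(x-0)^{-1}g(x+0)$ is the direct sum of a signed $r$-cycle of determinant one and an identity matrix. It has the same eigenvalues as the jump of $g_*$. So the two jumps are conjugate in $O(M)$, and also in $SO(M)$ because of the identity block.

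Choose a smooth null-homotopic loop $b:\R\to SO(M)$, equal to $I$ outside a compact set and equal to such a conjugating matrix near each endpoint. Then $a=gb^{-1}g_*^{-1}$ is a smooth loop too, and $g=ag_*b$. Its class lies in $\pi_1(SO(M))=\Z_2$.

Suppose first that $a$ is not null-homotopic. Deform $b$ to $I$, and deform $a$ to a loop that winds once around $SO(2)$ in the last block. The compressions stay Fredholm, since smooth loops commute with $\Pi$ modulo compact operators. At the end of the deformation the last block splits into two scalar symbols with winding numbers $\pm1$, so the kernel is one-dimensional. By Step 2, $\ker W(g)\ne0$. Then \eqref{eq:Delta} and Proposition \ref{prop:lead} give $\vartheta_{p,q}=0$, and $F_N\to0$.

\emph{Step 4: the sign.} Suppose now that $a$ is null-homotopic. Subdividing homotopies shows that $a$ and $b$ are smooth factors with real antisymmetric exponents. Multiply all exponents by $t\in\C$ to obtain factors $a(t),b(t)$. Let $\widetilde a(t),\widetilde b(t)$ be their lifts through the exponential map, and let $\widetilde g_*$ be a lift of $g_*$ as in Step 1. Put
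\[
F_N(t)=\frac{\bigl\langle\Sigma\bigl(\widetilde a(t)\,\widetilde g_*\,\widetilde b(t)\bigr)\bigr\rangle}{\langle\Gamma(g_*)\rangle}.
\]
This function is entire and $F_N(0)=1$. At $t=1$ the lift of $g$ is continuous away from the endpoints. It is therefore constant on each segment and equal to $1$ outside the segments, so $F_N(1)=F_N$.

By \eqref{eq:square} and Proposition \ref{prop:expand}, the functions $F_N(t)$ are locally uniformly bounded. By Montel's theorem it suffices to consider a locally uniform limit $F$. For real $t$ we have $F(t)^2=|\mathcal D(t)|^2$, where $\mathcal D(t)$ is the determinant $\Delta_\Pi$ for $a(t),b(t)$. Thus $F$ is real on $\R$ and $F(0)=1$.

We claim that every real zero $t_0$ of $F$ has even order. Put $W_t=W(a(t)g_*b(t))$. By Rellich's theorem, the eigenvalues $\mu_i(t)$ of $W_t^*W_t$ that vanish at $t_0$ can be labelled analytically near $t_0$. They are nonnegative, so each vanishes to even order. They are positive for $t\ne t_0$ close to $t_0$, because the zeros of $\mathcal D$ are isolated. By Step 2 they come in identical pairs.

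The operator $\Pi G\Pi$ in \eqref{eq:Delta} has the same singular values as $W_t$. Replacing the small ones by $1$ gives a uniformly invertible operator, for which the determinant \eqref{eq:Delta} is bounded above and below. Hence $|\mathcal D(t)|$ is comparable to $\prod_i\mu_i(t)^{1/2}$ near $t_0$. This product contains one factor $\mu_i(t)$ from each pair, so it vanishes to even order. The claim follows.

So $F$ does not change sign on $\R$, and $F(1)\ge0$. Theorem \ref{thm:Is} is proved. \qed

\end{document}
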